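# Abelian Covers Branched along Curves of Bounded Genus and Alexander Polynomials of Conic-line Arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a complex plane curve whose irreducible components have geometric genus at most $g$. We prove that every eigenspace in the first cohomology of an abelian cover branched along $C$ either comes from a pencil or has dimension bounded in terms of $g$ alone. The degree, the number of components and the singularities of $C$ are arbitrary. In particular, the multiplicities of the roots of Alexander polynomials of irreducible rational plane curves are bounded by an absolute constant. We also show that, apart from powers of $t-1$, only finitely many Alexander polynomials occur for conic-line arrangements that do not come from a pencil of lines or conics.

## Introduction

Let $C\subset\mathbb P^2$ be a reduced complex curve, and let $X$ be a smooth projective surface with a faithful action of a finite abelian group $G$ such that:

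(i) the quotient $X/G$ is birational to $\mathbb P^2$;

(ii) the resulting cover of $\mathbb P^2$ is unramified outside $C$.

For a non-trivial character $\chi$ of $G$, put $r(\chi)=\dim H^1(X,\mathbb C)_\chi$.

These numbers, which go back to Zariski [Z], are a classical means of detecting Zariski pairs. They include the multiplicities of the roots $\ne1$ of the Alexander polynomial $\Delta_C$, which arise from the cyclic covers $z^N=f$ for a reduced equation $f$ of $C$ [Li1]. The root $1$ has multiplicity $n-1$, where $n$ is the number of components.

There is one obvious source of large values of $r(\chi)$.

**Definition.** A character $\chi$ with $r(\chi)>0$ is *of pencil type* if a smooth model of $X/\ker\chi$ has an equivariant map with connected fibers onto a curve $\Sigma$, and all of $H^1(X,\mathbb C)_\chi$ is pulled back from $\Sigma$.

In that case $X/\ker\chi$ is birational to the pull-back of a cyclic cover $\Sigma\to\mathbb P^1$ with $r(\chi)+2$ branch points, under a pencil $\mathbb P^2\dashrightarrow\mathbb P^1$ with irreducible general member.

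Our problem is to decide how large $r(\chi)$ can be otherwise (cf. [Li2]). The closest earlier results are the following:

- Covers that do not come from pencils were studied by Catanese and Ciliberto [CC], following de Franchis and Comessatti, and by Artal, Cogolludo and Libgober [ACL].
- For irreducible curves with nodes and cusps, Cogolludo and Libgober [CL] identified $\deg\Delta_C$ with a Mordell–Weil rank and proved $\deg\Delta_C\le\frac53\deg C-2$. Kloosterman [Kl] improved the linear constant.
- Xie, Yu and Zheng [XYZ] proved that the roots of $\Delta_C$ have order at most $5$ for arrangements of non-concurrent lines. Roots of order $7$ occur for conic-line arrangements [DPS].

Our starting point is the work of Bannai, Kawana, Masuya and Tokunaga [BKMT]. Their Zariski pairs are built from rational and elliptic curves coming from sections and trisections of elliptic surfaces, and are distinguished by splitting types. We show that the classical invariants are uniformly bounded on the whole class of such curves.

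**Theorem 1.** *There is an absolute constant $c_0$ with the following property. Put $c(g)=\exp\big(c_0(g+1)^2\big)$. If every irreducible component of $C$ has geometric genus at most $g$, then every non-trivial character $\chi$ either satisfies $r(\chi)\le c(g)$ or is of pencil type.*

**Corollary 2.** *Let $C$ have $n$ components, all of geometric genus at most $g$.*

*(i) Every root of $\Delta_C$ has multiplicity at most $\max\{c(g),n\}$.*

*(ii) Let $f\in\mathbb C[u,v]$ define the affine part of $C$, possibly with multiplicities, and assume that $f$ is not a sixth power. Then $y^2=x^3+f$ has rank at most $2c(g)$ over $\mathbb C(u,v)$, unless it is a base change of an elliptic curve over a subfield $\mathbb C(\tau)$.*

For components of bounded degree we also bound the orders of the roots.

**Theorem 3.** *For every $\delta$ there is a constant $c'(\delta)$ with the following property. If $C$ has $n$ components, all of degree at most $\delta$, then one of the following holds:*

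*(i) there is a pencil of degree at most $\delta$, with irreducible general member, such that each component of $C$ lies in a member;*

*(ii) $\deg\Delta_C\le n-1+c'(\delta)$.*

Since $\Delta_C$ is a product of cyclotomic polynomials, $\Delta_C/(t-1)^{n-1}$ takes only finitely many values in case (ii).

**Remark.** The constants are very large. We do not know whether the dependence on $g$ in Theorem 1 can be removed.

The main tool is the system of linear differential equations satisfied by the integrals of the holomorphic $1$-forms in one eigenspace. When $r(\chi)$ is large, a degree count in the spirit of the Plücker formulas shows that its characteristic variety has small degree. This confines most singular points of the branch curve to a curve of small degree. On a suitable birational model of the plane, this is incompatible with inequalities of Bogomolov–Miyaoka–Yau type.

Section 1 collects facts on cyclic covers and proves two inequalities. The birational model is chosen in Section 2, and the differential equations are studied in Section 3. Theorem 1 and Corollary 2 are proved in Section 4, and Theorem 3 in Section 5. Section 6 contains examples.

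## 1. Cyclic covers and curves on rational surfaces

### 1.1 Some terminology and notation

We write $x\lesssim y$ if $x\le cy$ for a positive constant $c$. In Sections 1–4 all such constants are absolute.

Put $\mathbb K=\mathbb C(\mathbb P^2)$. A *model* is a smooth projective surface $Y$ with function field $\mathbb K$. We denote its canonical class, tangent bundle and Picard number by $K$, $T$ and $\rho$, so that $K^2=10-\rho$ and $c_2(Y)=\rho+2$. The Euler number is denoted by $e$. For a reduced curve $D\subset Y$, we let $S(D)$ be the sum of the multiplicities of all its singular points, including infinitely near ones.

Replacing $X$ by a resolution of $X/\ker\chi$, we assume that $G$ is cyclic of order $N$ and that $\chi$ is faithful. The number $r=r(\chi)$ and the property of being of pencil type are the same for all faithful characters, since these are Galois conjugate. Put $W_\chi=H^0(X,\Omega^1_X)_\chi$, so that $H^1(X,\mathbb C)_\chi=W_\chi\oplus\overline{W_{\bar\chi}}$.

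Let $\|x\|$ be the distance from $x$ to $\mathbb Z$.

**Lemma 1.1.** *For $x\in\frac1N\mathbb Z\setminus\mathbb Z$, the mean of $\|jx\|$ over $j\in(\mathbb Z/N)^\times$ is at least $1/13$.*

*Proof.* We have $2\pi\|y\|\ge1-\cos2\pi y$. If $x$ has order $q\ge2$ modulo $\mathbb Z$, the mean of $\cos2\pi jx$ is $\mu(q)/\varphi(q)\le1/2$. So the mean of $\|jx\|$ is at least $1/(4\pi)$. ∎

### 1.2 Characters that are not of pencil type

Part (i) of the next lemma is the classical argument of de Franchis (cf. [CC]).

**Lemma 1.2.** *Suppose that $r\ge3$ and that $\chi$ is not of pencil type. Let $\chi'$ be a faithful character.*

*(i) One of $W_{\chi'}$, $W_{\bar\chi'}$ is zero, and the other has dimension $r$.*

*(ii) A subspace of $W_{\chi'}$ on which the wedge product vanishes has dimension at most $11$.*

*(iii) Let $Y$ be a model with reduced branch divisor $D$, and let $F$ be a general fiber of a fibration $Y\to\mathbb P^1$ with connected fibers. Then $r\le13+(K+D)\cdot F$.*

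*Proof.* (i) The wedge of a form in $W_{\chi'}$ and a form in $W_{\bar\chi'}$ is an invariant holomorphic $2$-form, so it is zero. If both spaces are non-zero, all forms in their sum are therefore pointwise proportional. This sum has dimension at least $2$. By the Castelnuovo–de Franchis theorem it is pulled back by a fibration, which is equivariant because $G$ preserves the sum. Then $\chi$ is of pencil type, a contradiction.

(ii) Such a subspace of dimension at least $2$ is likewise pulled back from a $G$-cover $\Sigma\to\mathbb P^1$. Let $x_1,\dots,x_{s+2}\in\frac1N\mathbb Z/\mathbb Z$ be its non-trivial local monodromies. By the Chevalley–Weil formula, the faithful eigenspaces of $H^0(\Omega^1_\Sigma)$ have dimensions $-1+\sum_b\{jx_b\}\le s$, for $j\in(\mathbb Z/N)^\times$. By (i), one of the dimensions for $j$ and $-j$ is zero. Hence $\sum_b\|jx_b\|\le1$ for all $j$, and Lemma 1.1 gives $s+2\le13$.

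(iii) Take $\chi'$ with $\dim W_{\chi'}=r$ and restrict the forms to the preimage of $F$. The image has dimension at most $b_1(F\setminus D)\le2+(K+D)\cdot F$. The kernel is defined by a cohomological condition, so it is the same for all general fibers. Its elements are thus pointwise proportional, and (ii) applies. ∎

We also use the fact that a fibration of a model, or a pencil of plane curves with irreducible general member, has at most two multiple members. Indeed, the orbifold fundamental group of the base must be trivial (see [CL, §2]).

### 1.3 Two inequalities

In this subsection $D$ is any reduced curve on a model $Y$, with $n$ components of geometric genera $g_i\le g$. Put $S=S(D)$ and $\gamma=\sum(2g_i-2)$. Let $\pi:\tilde Y\to Y$ be the minimal sequence of blow-ups making the strict transform $\tilde D$ smooth. Then
$$K_{\tilde Y}\cdot\tilde D=K\cdot D+S,\qquad \tilde D^2=\gamma-K\cdot D-S,\qquad K_{\tilde Y}^2\ge K^2-S/2.\tag{1}$$

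The first inequality is a simple variant of Miyaoka's orbibundle method [Mi].

**Lemma 1.3.** *Let $k\ge2$ be an integer such that $(K+D/k)\cdot A\ge0$ for some nef class $A\not\equiv0$. Then*
$$K\cdot D\lesssim k\rho+(g+1)n+S/k.$$

*Proof.* Take a finite cover $p:\hat Y\to\tilde Y$ with $p^*\tilde D=k\hat D$, where $\hat Y$ and $\hat D$ are smooth [Laz, Proposition 4.1.12]. The image $Q$ of $\pi^*\Omega^1_Y\to\Omega^1_{\tilde D}$ is a line bundle on $\tilde D$ of degree at most $\gamma$. Put
$$\mathcal E=\ker\big(p^*\pi^*\Omega^1_Y\to p^*Q|_{\hat D}\big)\otimes\mathcal O(\hat D).$$

Take coordinates $(l,x)$ with $\tilde D=\{l=0\}$, and write $l=z^k$. A section of $\mathcal E$ has the form $z^{-1}(\alpha\,dl+z\beta\,dx)$. Hence $\mathcal E\subset\Omega^1_{\hat Y}(\log\hat D)$. The formulas for an elementary modification give
$$c_1(\mathcal E)=p^*(\pi^*K+\tilde D/k),\qquad c_2(\mathcal E)\le(\deg p)\big(c_2(Y)+\gamma/k\big).$$

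Suppose that $c_1(\mathcal E)^2>\max\{0,4c_2(\mathcal E)\}$. Then $c_1(\mathcal E)$ is big, by the hypothesis and the Hodge index theorem. Bogomolov's instability theorem gives a line bundle $L\subset\mathcal E$ with $2L-c_1(\mathcal E)$ big, so $L$ is big. But by the Bogomolov–Sommese theorem, $\Omega^1_{\hat Y}(\log\hat D)$ contains no big line bundle. Therefore
$$K^2+\tfrac2kK\cdot D+\tfrac1{k^2}(\gamma-K\cdot D-S)\le4\max\{0,\,c_2(Y)+\gamma/k\}.$$
The lemma follows, since $-2n\le\gamma\le2gn$. ∎

Put $U=Y\setminus D$. Let $\operatorname{vol}(U)$ be the volume of $K_{Y'}+D'$, where $(Y',D')$ is a simple normal crossing completion of $U$.

**Lemma 1.4.** $\operatorname{vol}(U)\le3\max\{0,e(U)+n\}$.

*Proof.* Assume that $\operatorname{vol}(U)>0$, and let $(\bar Y,\bar D)$ be a minimal model of $(Y',D')$. Langer's inequality [La, Corollary 5.2] for log canonical pairs with nef log canonical class gives $(K_{\bar Y}+\bar D)^2\le3e_{\rm orb}(\bar Y,\bar D)$. The local orbifold Euler numbers are $0$ on $\bar D$ and at most $1$ elsewhere. Hence $\operatorname{vol}(U)\le3e(\bar Y\setminus\bar D)$.

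Each step of the minimal model program contracts a smooth rational curve. If the curve is not in the boundary, it meets the boundary in at most one point by adjunction, and the Euler number of the complement drops. If it is in the boundary, the complement changes only when a whole connected component of the boundary disappears. In that case one point is added, and this happens at most $n$ times. ∎

## 2. Adjoint models

In Sections 2 and 3 we assume that $r\ge3$ and that $\chi$ is not of pencil type. Fix a model $Y_0\to\mathbb P^2$ whose reduced branch divisor $D_0$ has simple normal crossings. Its components have genus at most $g$. Classes on surfaces dominated by $Y_0$ are identified with their pull-backs.

### 2.1 General properties

Let $0<t\le1/4$ be rational, and run the minimal model program for $(Y_0,tD_0)$. Let $(\bar Y,t\bar D)$ be any stage of it. Let $Y$ be the minimal resolution of $\bar Y$, let $D$ be the branch divisor on $Y$, and let $B$ be the pull-back of $\bar D$ to $Y$.

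**Lemma 2.1.** *The surface $\bar Y$ has only Du Val singularities. We have $0\le B\le D$, $K\cdot D=K\cdot B$ and $D^2\le B^2$. The multiplicity of $B$ at each point is less than $2/t$.*

*Proof.* The pull-back of $K_{\bar Y}+t\bar D$ is $K+\Delta$, with $0\le\Delta\le tD$. An exceptional curve $E$ of $Y\to\bar Y$ is smooth and rational, and $K\cdot E\ge0$. Since
$$0=(K+\Delta)\cdot E\ge K\cdot E+tE^2=(1-t)K\cdot E-2t,$$
we get $K\cdot E=0$. Thus the singularities are Du Val and $\Delta=tB$. The other claims hold because $D-B$ is exceptional and $(Y,tB)$ is klt. ∎

**Lemma 2.2.** *If $K_{Y_0}+tD_0$ is not pseudoeffective, then $r\lesssim1/t$.*

*Proof.* The program ends with a conic bundle or a Du Val del Pezzo surface. Take the ruling in the first case, and a general pencil in $|-3K_{\bar Y}|$ in the second. A general member $F$ has bounded genus and avoids the singular points. It satisfies $tD\cdot F<-K\cdot F\le27$. Blow up the base points and apply Lemma 1.2 (iii). ∎

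Now suppose that $K_{Y_0}+tD_0$ is pseudoeffective, and let $\bar Y$ be the last stage. Then $P=K+tB$ is nef. For $t\le1/16$ put
$$A=K+2tB,\qquad d=A\cdot D=A\cdot B,\qquad \mu=6td.$$
Degrees and slopes of sheaves are taken with respect to $A$.

**Lemma 2.3.** *The class $A$ is nef and $A\not\equiv0$. Moreover:*

*(i) $|K\cdot D|\le2d$, $\;-td\le K\cdot A\le4td$, $\;A^2\ge td$ and $\;\rho\le10+5td$.*

*(ii) Every non-zero subsheaf of $\operatorname{Sym}^jT$ has slope at most $j\mu$. Every quotient of rank $h$ has degree at least $-hj\mu$.*

*Proof.* We first show that $K+B/3$ is nef. Let $E$ be an irreducible curve. If $B\cdot E\ge0$, then $(K+B/3)\cdot E\ge P\cdot E\ge0$. If $B\cdot E<0$, then $K\cdot E\ge1$, and
$$B\cdot E\ge E^2\ge-K\cdot E-2\ge-3K\cdot E.$$
So $K+B/3$ is nef, and hence so is $A$. If $A\equiv0$, then $P\equiv-tB$ is nef. This forces $B=0$ and $K\equiv0$, which is absurd.

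(i) From $(K+B/3)\cdot B\ge0$ we get $d\ge(1-6t)K\cdot B$. From $P\cdot B\ge0$ we get $-K\cdot B\le tB^2\le d$. This proves the first claim, and also
$$-K^2\le2tK\cdot B+t^2B^2\le5td.$$
Next, $K\cdot A=P\cdot A-td\ge-td$ and $A^2=P\cdot A+td\ge td$. If $K\cdot A>0$, then $K^2\le0$ because $K$ is not big. In that case $K\cdot A\le2tK\cdot B\le4td$.

(ii) We use the theorem of Campana and Păun [CP]: for a log smooth pair with pseudoeffective log canonical class, every quotient of the orbifold cotangent bundle has non-negative degree on every movable class. For $(Y_0,tD_0)$ this bundle contains the ordinary cotangent bundle and has determinant $K_{Y_0}+tD_0$. Hence each line bundle in $\Omega^1_Y$ has degree at most $P\cdot A\le5td$.

Since $T=\Omega^1_Y(-K)$, both $T$ and $\Omega^1_Y$ have maximal slope at most $\mu$. Maximal slopes with respect to movable classes are additive under tensor products [GKP], which gives (ii). ∎

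### 2.2 The choice of the parameter

Put $v=\operatorname{vol}(K_{Y_0}+D_0/4)$.

**Lemma 2.4.** *Let $m\ge4$, and suppose that $K_{Y_0}+2^{-2m}D_0$ is pseudoeffective. Then for some $t=2^{-i}$ with $m\le i<2m$ we have $tB^2\le16v/m$.*

*Proof.* Run the programs for $t_i=2^{-i}$, $i=2,\dots,2m$, one after another. A curve contracted in a step between Du Val surfaces has non-positive canonical degree. So a step for $t_i$ is also a step for $t_{i+1}$, and the above applies at every stage. Write $P_i$, $B_i$ for the resulting divisors, and put $x_i=P_i\cdot B_i=P_i\cdot D_0\ge0$.

For $i\ge3$,
$$(\tfrac14-t_i)x_i\le P_i\cdot(K_{Y_0}+\tfrac14D_0)=P_i\cdot P_2\le(K_{Y_0}+\tfrac14D_0)\cdot P_2=v.$$
Thus $x_m\le8v$.

Next write $P_i-t_{i+1}B_i=P_{i+1}+E$, where $E$ is effective and exceptional over the next surface. Then $t_{i+1}E\cdot B_i=E\cdot P_i-E^2\ge0$, so
$$x_{i+1}=P_{i+1}\cdot B_i\le x_i-t_{i+1}B_i^2.$$
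Summing gives $\sum_{i=m}^{2m-1}t_iB_i^2\le2x_m\le16v$. ∎

## 3. Differential equations for the integrals of $1$-forms

We keep the notation of Lemma 2.3 and write $D=D_1+\dots+D_n$. Throughout this section we assume
$$d>0,\qquad t\le1/c_1,\qquad r\ge c_1/t,\tag{2}$$
where $c_1$ is a sufficiently large absolute constant. Sections of $\operatorname{Sym}^wT$ are regarded as functions on $T^*Y$.

**Proposition 3.1.** *There exist a reduced curve $\Gamma_0$ (possibly empty), a line bundle $M$, an integer $1\le w\le50$, and a section $\sigma$ of $\operatorname{Sym}^wT\otimes M$ with the following properties:*

*(i) $\sigma$ has finitely many zeros and is square-free as a binary form over $\mathbb K$.*

*(ii) $\Gamma_0\cdot A\lesssim td$ and $|M\cdot A|\lesssim td$.*

*(iii) $\sigma$ vanishes on the conormal vectors of each $D_i\not\subset\Gamma_0$.*

*(iv) Every ordinary multiple point of $D$ outside $\Gamma_0$ is a zero of $\sigma$.*

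The proof occupies Sections 3.1–3.3.

### 3.1 A degree count

Let $\omega\in W_\chi$, and let $l_i$ be a local equation of $D_i$. Near a general point of $D_i$, a primitive of $\omega$ has the form
$$\phi=\text{constant}+l_i^{a_i}\cdot(\text{holomorphic function}).\tag{3}$$
Here $0<a_i<1$ is determined by the restriction of $\chi$ to the inertia group. Replacing $\chi$ by $\chi^j$ replaces $a_i$ by $\{ja_i\}$. By Lemmas 1.1 and 1.2 (i), we may therefore assume that
$$\dim W_\chi=r,\qquad \sum a_iD_i\cdot A\ge d/13.$$
Let $\mathcal L$ be the $\chi$-eigensheaf of functions on the normalization of $Y$ in $\mathbb C(X)$. It is a line bundle of class $-\sum a_iD_i$.

Let $\mathcal D_{\mathbb K}$ be the ring of differential operators with coefficients in $\mathbb K$. Let $\mathcal S$ be the $(r+1)$-dimensional space of germs, at a general point, spanned by $1$ and the primitives of the forms in $W_\chi$. Let $J\subset\mathcal D_{\mathbb K}$ be its annihilator.

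The principal symbols of elements of $J$ form a graded ideal $\operatorname{gr}J\subset\mathbb K[\xi,\eta]$. Let $h(j)$ be its codimension in degree $j$, and put $H(k)=\sum_{j=1}^kh(j)$.

Write $\psi=\prod l_i^{-a_i}$ locally. The rings $\psi^{-1}\mathcal D_Y\psi$ do not depend on the local equations. They define a sheaf $\mathcal D\subset\mathcal D_{\mathbb K}$, locally isomorphic to $\mathcal D_Y$, with graded ring $\operatorname{Sym}T$. Put
$$\mathcal F_k=\mathcal D^{\le k}/(J\cap\mathcal D^{\le k}).$$
Then $\mathcal F_j/\mathcal F_{j-1}$ is a quotient of $\operatorname{Sym}^jT$ of rank $h(j)$.

Applying an operator to the function $1$ defines a map $\mathcal F_k\to\mathcal O(kD)$, whose kernel has rank $H(k)$. An operator in this kernel kills constants. By (3), it sends each primitive to a section of $\mathcal L$. So the kernel embeds in $\mathcal L^{\oplus r}$ outside a finite set, and
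$$\deg\mathcal F_k\le kd-H(k)\,d/13.\tag{4}$$
On the other hand, Lemma 2.3 (ii) gives $\deg\mathcal F_k\ge-k\mu H(k)$. Hence
$$H(k)\le26k\qquad\text{for }k\le k_1:=\lfloor1/(156t)\rfloor.$$

Since $\sum_{j=1}^{50}(j+1)>26\cdot50$, the ideal $J$ contains a non-zero operator of order at most $50$. Therefore $h\le50$, and $h$ is non-increasing from $j=50$ on.

Moreover $h(k_1)\ge1$. Otherwise $\dim_{\mathbb K}\mathcal D_{\mathbb K}/J\le1+26k_1$. This dimension bounds the number of independent solutions of $J$, which is at least $r+1$, contradicting (2).

Now consider the values of $h$ at the $51$ largest powers of $2$ not exceeding $k_1$. Two consecutive ones agree. So there is an even $k$ with $200\le k\le k_1$ and $1/k\lesssim t$ such that $h$ has a constant value $w_0\in[1,50]$ on $[k/2,k]$.

Recall that a non-zero space $V$ of binary forms with $\dim(\xi V+\eta V)=\dim V+1$ consists of all multiples, in its degree, of a single form. Hence there is a form $\sigma_0$ of degree $w_0$ with
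$$(\operatorname{gr}J)_j=\sigma_0\cdot\mathbb K[\xi,\eta]_{j-w_0}\qquad(k/2\le j\le k).\tag{5}$$
We regard $\sigma_0$ as a section of $\operatorname{Sym}^{w_0}T\otimes M_0$ with finitely many zeros, for a suitable line bundle $M_0$.

### 3.2 The characteristic variety

Put $u=k/2$, and let $I$ be the left ideal generated by $J^{\le u}$.

**Lemma 3.2.** *The ideal $\operatorname{gr}I$ agrees with $\operatorname{gr}J$ in degrees $\le u$, and with $(\sigma_0)$ in all degrees $\ge u$. In particular, $J^{\le k}\subset I$.*

*Proof.* Put $s=u-w_0$, and choose $R_0,\dots,R_s\in J$ with symbols $\sigma_0\xi^i\eta^{s-i}$. Then $\partial_xR_i-\partial_yR_{i+1}\in J^{\le u}$. It follows that the $\mathbb K$-span of
$$J^{\le u-1},\qquad \partial_y^bR_i\ \ (i<s,\ b\ge0),\qquad \partial_x^a\partial_y^bR_s\ \ (a,b\ge0)$$
is stable under $\partial_y$ and $\partial_x$. So this span is $I$. The symbols of the last two families are $\sigma_0$ times distinct monomials, and they span $(\sigma_0)$ in degrees $\ge u$. The final assertion follows from (5). ∎

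Let $I'/I$ be the largest submodule of $\mathcal D_{\mathbb K}/I$ that is finite-dimensional over $\mathbb K$.

**Lemma 3.3.** *The ideal $I'$ annihilates the function $1$.*

*Proof.* A symbol of $I'$, multiplied by any monomial of high degree, lies in $\operatorname{gr}I$. It is therefore divisible by $\sigma_0$. So $\operatorname{gr}I'$ and $\operatorname{gr}I$ agree in degrees $\ge u$, and $\dim_{\mathbb K}I'/I\le50k<r$.

Each $\phi\in\mathcal S$ defines a $\mathcal D_{\mathbb K}$-linear map from $I'/I$ to meromorphic germs. Such maps form a complex vector space of dimension at most $\dim_{\mathbb K}I'/I$. Hence $I'$ kills some non-zero $\phi\in\mathcal S$.

If $\phi$ is constant we are done. Otherwise $d\phi$ is a non-zero holomorphic form on $X$, so it has a non-zero period $c$. By analytic continuation, $I'$ also kills $\phi+c$. ∎

Put $\mathcal M=\mathcal D/(I'\cap\mathcal D)\subset\mathcal D_{\mathbb K}/I'$. Its characteristic variety $\operatorname{Ch}\mathcal M\subset T^*Y$ is the common zero set of the symbols of local sections of $I'\cap\mathcal D$. It has dimension at most $3$. Every non-zero submodule of $\mathcal M$ has infinite generic rank, so it is not holonomic.

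We apply the Gabber–Kashiwara theorem [Ka, Chapter 2]: if all non-zero coherent submodules of a coherent $\mathcal D$-module have characteristic varieties of the same dimension, then its characteristic variety is equidimensional. Thus every component of $\operatorname{Ch}\mathcal M$ has dimension $3$. The components dominating $Y$ lie in $\{\sigma_0=0\}$. The others form $T^*Y|_{\Gamma_0}$ for a reduced curve $\Gamma_0$. Hence
$$T^*Y|_{\Gamma_0}\subset\operatorname{Ch}\mathcal M\subset\{\sigma_0=0\}\cup T^*Y|_{\Gamma_0}.\tag{6}$$

### 3.3 The proof of Proposition 3.1

Let $k/2\le j\le k$. By (5), (6) and Lemma 3.2, the symbols of order $j$ of $J\cap\mathcal D^{\le j}$ form a subsheaf of full rank in $\sigma_0\cdot\operatorname{Sym}^{j-w_0}T(-M_0-\Gamma_0)$. Since $\deg\operatorname{Sym}^jT=-\binom{j+1}2K\cdot A$, we obtain
$$\deg(\mathcal F_j/\mathcal F_{j-1})\ge(j-w_0+1)(M_0+\Gamma_0)\cdot A-50j\mu.$$
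For $j<k/2$ this degree is at least $-50j\mu$. The coefficients $j-w_0+1$ add up to at least $k^2/4$, so (4) gives
$$(M_0+\Gamma_0)\cdot A\lesssim d/k+\mu\lesssim td.$$

Write $\sigma_0=\sigma\sigma'$, where $\sigma$ is the square-free part and both factors have finitely many zeros. Correspondingly $M_0=M+M'$. By Lemma 2.3 (ii), $M\cdot A$ and $M'\cdot A$ are at least $-50\mu$. This proves (i) and (ii).

By Lemma 3.3, each local section of $I'\cap\mathcal D$ is conjugate to a regular differential operator that has the same symbol and kills $\psi$. Since $a_i\notin\mathbb Z$, the most singular term along $D_i$ shows that this symbol vanishes on $dl_i$. So the conormal vectors of $D_i$ lie in $\operatorname{Ch}\mathcal M$, and (6) gives (iii).

Finally, let $p$ be an ordinary multiple point of $D$. By (6), it suffices to show that $T_p^*Y\subset\operatorname{Ch}\mathcal M$. If not, some regular operator killing $\psi$ has a non-zero symbol $q$ at $p$. Taking lowest homogeneous parts in local coordinates, we get
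$$q(\partial)\psi_0=0,\qquad \psi_0=\prod_\beta\lambda_\beta^{-a_\beta},$$
where the $\lambda_\beta$ are the linear forms defining the tangents to the branches.

The operator $q(\partial)$ is a product of constant vector fields. Applying them one at a time, we find a non-zero rational function $R$ such that $R\psi_0$ is killed by a non-zero constant vector field. Then the divisor of the rational function $(R\psi_0)^N$ is a union of parallel lines. But it contains all the lines $\lambda_\beta=0$, and there are at least two of them through $p$. This contradiction proves (iv). ∎

### 3.4 The Euler number of the complement

**Proposition 3.4.** *Under assumption (2), $\;e(Y\setminus D)\lesssim d+(g+1)n+1/t$.*

*Proof.* Let $\Gamma$ be the reduced union of $\Gamma_0$, the exceptional curves of $Y\to\bar Y$ and, if $w\ge2$, the discriminant of $\sigma$. The discriminant has class $(2w-2)M-w(w-1)K$, so $\Gamma\cdot A\lesssim td$. By the Hodge index theorem and $A^2\ge td$,
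$$|L\cdot A|\lesssim td\quad\Longrightarrow\quad L^2\lesssim td\tag{7}$$
for every class $L$.

Let $p\notin\Gamma$ be a point with $\sigma(p)\ne0$. Near $p$, the section $\sigma$ defines $w$ pairwise transversal regular foliations. By Proposition 3.1 (iii), each branch of $D$ at $p$ is a leaf of one of them. So $p$ is at worst an ordinary multiple point of $D$, and by (iv) it is not a singular point.

Hence $D$ can be singular outside $\Gamma$ only when $w=1$, and only at zeros of $\sigma$. By (7), the number of these zeros is at most
$$c_2(T\otimes M)=c_2(Y)-K^2/4+(M-K/2)^2\lesssim1+td.$$
By Lemma 2.1, fewer than $2/t$ branches pass through each of them outside $\Gamma$.

Write $D=D'+D''$, where $D''$ consists of the components contained in $\Gamma$. By the preceding paragraph and (7),
$$-e(D'\setminus D'')\le-e(D'\setminus\Gamma)\lesssim gn+\Gamma\cdot D'+d+1/t,$$
$$-e(D'')\le(K+D'')\cdot D''=(D''+K/2)^2-K^2/4\lesssim1+td.$$

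As $e(Y)\lesssim1+td$, it remains to bound $\Gamma\cdot D'$. Since $D'\le B\le D$,
$$\Gamma\cdot D'\le\Gamma\cdot B+\sum_{E\subset D''}\max\{0,-E^2\}.$$
Here $\Gamma\cdot B=\Gamma\cdot(A-P)/t\lesssim d$. For a component with $E^2<0$ we have
$$-E^2-2\le K\cdot E\le A\cdot E-2tE^2,$$
and so $-E^2\le2A\cdot E+4$. Thus $\Gamma\cdot D'\lesssim d+n$. ∎

## 4. The proof of Theorem 1 and Corollary 2

Assume that $\chi$ is not of pencil type. Put $m=c_2(g+1)^2$, where $c_2$ is a large absolute integer. We prove that $r\lesssim2^{4m}$.

We may assume that $r\ge c_12^{2m}$. By Lemma 2.2, we may also assume that $K_{Y_0}+2^{-2m}D_0$ is pseudoeffective. Choose $t$ and $Y$ as in Lemma 2.4. Then $2^{-2m}\le t\le2^{-m}\le1/m^2$.

### 4.1 A bound for $d$

We claim that $d\lesssim1/t$. We may assume that $d>0$, so that (2) holds. Put
$$Z=d+(g+1)n+1/t,\qquad U=Y\setminus D.$$
Then $\rho\lesssim tZ$. Lemma 1.4 and Proposition 3.4 give $\operatorname{vol}(U)\lesssim Z$.

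A pluricanonical form on $Y_0$ with logarithmic poles along $D_0$ is regular on $U$ and logarithmic on any normal crossing completion of $U$. Hence $v\le\operatorname{vol}(U)$, and
$$tB^2\lesssim Z/m.\tag{8}$$

Since $(K+D)\cdot A>0$, we have
$$(K_{\tilde Y}+\tilde D)^2\le\operatorname{vol}(K_{\tilde Y}+\tilde D)\le\operatorname{vol}(U).$$
By (1), the left side is at least $K^2+K\cdot D-2n+S(D)/2$. Therefore $S(D)\lesssim Z$.

Now $(K+D/m)\cdot A\ge(1/m-t)d\ge0$, so Lemma 1.3 applies with $k=m$. Together with (8), it gives
$$d=K\cdot D+2tB^2\lesssim Z/m+(g+1)n.\tag{9}$$

Next we bound $n$. Put
$$q_i=(K+D)\cdot D_i+3\ge1+D_i\cdot(D-D_i),\qquad q=\sum q_i.$$
By Lemma 2.1 and (8),
$$q\le K\cdot D+B^2+3n\lesssim Z/(mt).$$
The number of components with $q_i\ge r-10$ is $\lesssim tq\lesssim Z/m$.

Let $n'$ be the number of remaining components. By Turán's theorem, at least $n'^2/q$ of them are pairwise disjoint.

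Suppose that $\rho+2$ of them are pairwise disjoint. By the Hodge index theorem, three of these have self-intersection zero and proportional classes. Since $Y$ is rational, they are supports of full fibers of a fibration $Y\to\mathbb P^1$. One of these fibers, say $D_i$, is not multiple. Lemma 1.2 (iii) then gives $r\le10+q_i$, a contradiction.

Hence $n'^2\le(\rho+1)q\lesssim Z^2/m$, and so $n\lesssim Z/\sqrt m$. With (9) this gives
$$Z\lesssim(g+1)Z/\sqrt m+1/t=Z/\sqrt{c_2}+1/t.$$
For $c_2$ large we obtain $Z\lesssim1/t$, which proves the claim.

### 4.2 A bound for $r$

By the claim and Lemma 2.3, $\rho\lesssim1$. So the exceptional lattice of $Y\to\bar Y$ has bounded discriminant, and $B$ has bounded denominators. Thus every curve $F$ with $A\cdot F>0$ satisfies $t\lesssim A\cdot F$.

Take $\chi$ with $\dim W_\chi=r$, and fix $0\ne\omega\in W_\chi$. By Lemma 1.2 (ii), the space $\omega\wedge W_\chi$ has dimension at least $r-11$. Its elements are holomorphic $2$-forms on $X$ with a common character. On $Y$ they are a fixed radical times rational $2$-forms, with poles only along $D$ and of order less than $1$.

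They therefore define a linear system on $Y$ of dimension at least $r-12$, whose moving part $\Lambda$ satisfies
$$\Lambda\cdot A\le(K+D)\cdot A\le2d.$$

Suppose that the image of this system is a surface. Then $\Lambda^2\ge r-13>0$, so $\Lambda\cdot A>0$ and $d>0$. The Hodge index theorem gives
$$r-13\le4d^2/A^2\le4d/t\lesssim t^{-2}.$$

Suppose that the image is a curve. Then $\Lambda\equiv sF$, where $s\ge r-12$ and $F$ is an irreducible curve moving in a pencil. If $A\cdot F>0$, then $s\lesssim d/t\lesssim t^{-2}$. If $A\cdot F=0$, then $A$ and $F$ are proportional and $A^2=F^2=0$. Lemma 2.3 then gives $d=K\cdot A=0$. So $(K+D)\cdot F=0$, and $r\le13$ by Lemma 1.2 (iii).

In every case $r\lesssim t^{-2}\le2^{4m}$. This proves Theorem 1. ∎

### 4.3 The proof of Corollary 2

(i) If $r>c(g)$, the cover is pulled back by a pencil from a cover of $\mathbb P^1$ with $r+2$ branch points. At most two of the corresponding members are multiple. Each of the others has a component whose multiplicity is not divisible by the ramification index. That component is a branch curve, so it lies in $C$. Hence $r\le n$.

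(ii) Let $X$ have function field $\mathbb K(f^{1/6})$. It is branched at most along $C$ and the line at infinity. Points of the elliptic curve over $\mathbb K$ correspond to equivariant maps from $X$ to $y^2=x^3+1$ (cf. [CL]). Pulling back $dx/y$ embeds this group, modulo torsion, as a discrete subgroup of one space $W_\chi$. So the rank is at most $2r(\chi)$.

If the rank exceeds $2c(g)$, then $\chi$ is of pencil type. In that case $f^{1/6}$ is an element of $\mathbb K$ times an eigenfunction on $\Sigma$. Hence $f\in\mathbb C(\tau)\cdot\mathbb K^{\times6}$, where $\tau$ defines the pencil. ∎

## 5. The proof of Theorem 3

In this section implied constants depend on $\delta$. Put $\nu=\deg C$, so that $\nu/\delta\le n\le\nu$. Assume that (i) of Theorem 3 fails. Let $\lambda\ne1$ be a root of $\Delta_C$, of order $N$ and multiplicity $r$. Then $N$ divides $\nu$. It suffices to prove that $r\lesssim1$ and $N\lesssim1$.

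### 5.1 The multiplicities

By Theorem 1 we may assume that the character is of pencil type. Every component of $C$ is a branch curve, so it lies in a member of the pencil. Hence the pencil has degree $b>\delta$.

The preimage of a general line maps onto $\Sigma$ with degree $b$. The Riemann–Hurwitz formula gives $b(r-2)/2\le\nu$.

The pencil defines a foliation of degree at most $2b-2$, with no rational first integral of degree at most $\delta$. By [Pe], its $\delta$-th extactic polynomial is non-zero, has degree $\lesssim b$, and vanishes on every invariant curve of degree at most $\delta$. Hence $\nu\lesssim b$, and $r\lesssim1$.

### 5.2 The orders

Let $Y_0\to\mathbb P^2$ be the minimal sequence of blow-ups for which the total transform of $C$ has normal crossings. We may assume that $X$ maps to $Y_0$. The following observation, together with an inequality of Bogomolov type, is also the basis of [XYZ].

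**Lemma 5.1.** *There is a nef class $\Theta\not\equiv0$ on $Y_0$ that is orthogonal to every branch curve.*

*Proof.* Take a non-zero form $\omega$ in $W_\chi$ or $W_{\bar\chi}$, and let $\Theta$ be the push-forward of $\sqrt{-1}\,\omega\wedge\bar\omega$. A curve of $X$ dominating a branch curve is fixed pointwise by a non-trivial element of $G$. A curve of $X$ contracted to a point of $Y_0$ is rational, since the normalized cover has quotient singularities. In both cases $\omega$ restricts to zero. ∎

Suppose that $N$ is large. We derive a contradiction in three steps.

*Step 1: $S(C)\lesssim\nu$.*

Chains of infinitely near centers of $Y_0\to\mathbb P^2$ have bounded length, because the components have bounded degree. So over a point of multiplicity $m_p$, each exceptional curve has multiplicity at most $c_3m_p$ in the total transform, for a constant $c_3$. Call $p$ *heavy* if $c_3m_p\ge N$. All exceptional curves over the other points are branch curves.

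Let $h$ be the sum of $m_p$ over the heavy points. Perform only the blow-ups over heavy points, and let $C'$ be the strict transform of $C$. Then $K\cdot C'\lesssim h$. The pull-back of $C'$ to $Y_0$ is orthogonal to $\Theta$, so $C'^2\le0$. The genus formula gives
$$S(C')\le(K+C')\cdot C'+2n.$$
Hence $S(C)\lesssim h+\nu$.

Now blow up each heavy point just once. The resulting surface has $\rho\lesssim1+h/N$. Apply Lemma 1.3 to the strict transform of $C$ on it, with $k=\lfloor\sqrt N\rfloor$ and with $A$ the class of a line. We get
$$h-3\nu\lesssim\nu+h/\sqrt N.$$
For $N$ large this gives $h\lesssim\nu$. Thus $S(C)\le c_4\nu$ for a constant $c_4$.

*Step 2: a positive proportion of the components are members of one pencil.*

In this step "point" includes infinitely near points. Choose a rapidly decreasing sequence of constants $1=\varepsilon_0>\dots>\varepsilon_L>0$, with $L\ge2\delta c_4$. Since $\nu\ge N$, we may assume that $\varepsilon_L\nu$ is large.

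For some $i$, the multiplicities of $C$ lying in $[\varepsilon_{i+1}\nu,\varepsilon_i\nu)$ add up to at most $n/2$. So at least $n/2$ components avoid all points with such multiplicities.

Let $Y$ be the blow-up at the points of multiplicity at least $\varepsilon_i\nu$. There are at most $c_4/\varepsilon_i$ of them, and $Y_0$ dominates $Y$. The strict transforms of the components represent at most $\kappa=\delta(\delta+1)^{c_4/\varepsilon_i}$ classes on $Y$. So at least $n/(2\kappa)$ of the components just selected have the same class $F$.

By Noether's formula, their pairwise intersection numbers on $Y$ add up to at most $c_4\varepsilon_{i+1}\nu^2$. If $\varepsilon_{i+1}$ is small enough in terms of $\varepsilon_i$, this is less than the number of pairs. Hence $F^2=0$. These components are therefore fibers of a fibration $Y\to\mathbb P^1$, given by a pencil of degree at most $\delta$.

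*Step 3: every component lies in a fiber.*

A horizontal component of $C$ meets each of the fibers from Step 2 in a singular point of the strict transform of $C$. Since $S(C)\lesssim\nu$, the number of horizontal components is bounded. The number of exceptional curves of $Y\to\mathbb P^2$ is also bounded.

Consequently, all but a bounded number of the fibers from Step 2 are smooth and transversal to the rest of the total transform. Near such a fiber, $Y_0\to Y$ is an isomorphism. As this fiber is a branch curve, $\Theta\cdot F=0$.

By the Hodge index theorem, $\Theta$ is proportional to $F$. So every component of $C$ lies in a fiber, and (i) of Theorem 3 holds. This contradiction proves Theorem 3. ∎

## 6. Examples

### 6.1 Both alternatives in Theorem 1 occur

Let $C$ consist of $k\ge3$ general members of a general pencil of conics. Pulling back the cyclic cover of degree $k$ branched at the corresponding points of $\mathbb P^1$ gives $r(\chi)=k-2$. So characters of pencil type must be excluded, even for $g=0$.

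The dual of a smooth cubic is an irreducible sextic of genus $1$, with $\Delta_C=(t^2-t+1)^3$ (see [CL]). By Section 4.3, a character of pencil type satisfies $r(\chi)\le n$. So the corresponding characters are not of pencil type.

### 6.2 The group must be abelian

Let $\Sigma$ be a hyperelliptic curve of genus $\gamma$. The map $\Sigma\times\Sigma\to\operatorname{Sym}^2\mathbb P^1=\mathbb P^2$ is a Galois cover whose group is dihedral of order $8$. It is branched along a conic and $2\gamma+2$ tangent lines.

The space $H^1(\Sigma\times\Sigma,\mathbb C)$ consists of $2\gamma$ copies of the two-dimensional irreducible representation, and it is not pulled back from a single curve. Thus the analogue of Theorem 1 fails for dihedral covers, even over conic-line arrangements.

### 6.3 Arrangements arising from elliptic surfaces

Let $\mathcal Q$ be one of the quartics of [BKMT]. Add any finite set of images of sections of the associated elliptic surface, and any finite set of contact conics and cubics. The sections give rational curves of unbounded degree, but every component has genus at most $1$. Hence the single bound $c(1)$ of Theorem 1 applies to all these arrangements.

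Likewise, consider a Zariski tuple of cubic-conic-line arrangements, none of which is as in Theorem 3 (i). However large the tuple is, the number of different Alexander polynomials among its members is bounded by an absolute constant. Large tuples of this kind can therefore only be separated by other invariants, such as the splitting types used in [BKMT].
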